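\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.41cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\bbT{\mathbb{T}}
\def\Mi{\mathbb{M}}
\def\Cy{\mathbb{M}/\mathbb{Z}}
\def\AAA{\mathfrak{A}}
\def\BBB{\mathfrak{B}}
\def\B{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\CLoc{\mathbf{CLoc}}
\def\Diff{\mathrm{Diff}}
\def\Conf{\mathrm{Conf}}
\def\Mob{\mathrm{Mob}}
\def\Aut{\mathrm{Aut}}
\def\Ad{\operatorname{Ad}}
\def\supp{\operatorname{supp}}
\def\id{\mathrm{id}}

\title{Automatic continuity and the stress-energy tensor\\ of $2$d conformal AQFTs}
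\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every unitary representation of the group of compactly supported smooth diffeomorphisms of a manifold on a separable Hilbert space is continuous. This settles the automatic continuity problem for diffeomorphism groups when the target is a unitary group or the automorphism group of a von Neumann algebra. As a consequence, the purely categorical axioms of $2$-dimensional locally covariant conformal algebraic quantum field theory (AQFT) produce a stress-energy tensor. Every vacuum representation that obeys local quasi-equivalence is a diffeomorphism covariant conformal net, every conformal net on a separable Hilbert space arises in this way, and categorical chiralization recovers Rehren's chiral observables.
\end{abstract}

\tableofcontents

\section{Introduction and summary}\label{sec:intro}

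Conformal field theory in two dimensions has two formulations within algebraic quantum field theory (AQFT). In the locally covariant one \cite{BFV,Pinamonti}, a theory is a functor from conformal spacetimes to algebras. Benini, Giorgetti and Schenkel \cite{BGS} reduced such a functor to two algebras with an action of pairs of embeddings of $1$-manifolds, a description that also applies to homotopical theories \cite{BCS}. The embeddings act as the elements of an abstract category, and no topology enters.

The other formulation is that of conformal nets \cite{KL,AGT}. Here one postulates a \emph{strongly continuous} projective unitary representation of the diffeomorphism group. Its generator is the stress-energy tensor. The central charge, the classification results of \cite{KL,Carpi} and the construction of functorial field theories in \cite{HT} all rest on this postulate.

It is natural to ask whether the first formulation implies the second. The available routes to a stress-energy tensor need analytic input. The relative Cauchy evolution is assumed to be differentiable in \cite{BFV}, the L\"uscher--Mack theorem \cite{LM} starts from a Wightman field, and continuity is an axiom for the coordinate-free nets of \cite{BDH}. We show that the continuity is already encoded in the group law. Our main result, Theorem \ref{theo:main}, holds for manifolds of every dimension:
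\begin{quote}
\emph{Every homomorphism from the group of compactly supported smooth diffeomorphisms of a manifold to the unitary group of a separable Hilbert space is strongly continuous.}
\end{quote}
No measurability, positivity or invariant vector is assumed. The statement is false for $\bbR$, which has discontinuous characters. Here it applies to each flow because that flow sits inside the diffeomorphism group.

For homeomorphism groups, automatic continuity was proven by Rosendal and Solecki \cite{RS} for the line and the circle, and by Mann \cite{Mann} for all compact manifolds. These proofs blow up tiny balls to cover the manifold, using homeomorphisms close to the identity. That is impossible in the smooth topology, and the question for diffeomorphism groups is left open in \cite{Mann}. The closest result we know is Hurtado's theorem \cite{Hurtado}, in which the target is another diffeomorphism group. To our knowledge the unitary case is new, even for the circle. We do not settle the case of arbitrary separable target groups.

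The consequences for AQFT are as follows. Call a representation of a theory on a separable Hilbert space admissible if it is locally quasi-equivalent to its conformal transforms.
\begin{itemize}
\item In every admissible representation the conformal group acts continuously (Theorem \ref{theo:continuous}). A vacuum is not needed for this.
\item An admissible vacuum representation is a conformal net, so it carries two Virasoro algebras. All conformal nets on separable Hilbert spaces are obtained in this way (Theorem \ref{theo:net}).
\item For the theory associated with a net, the chiralization of \cite{BGS} on the line is exactly the algebra of Rehren's chiral observables \cite{Rehren}, and it contains the stress-energy tensor (Theorem \ref{theo:chiral}).
\end{itemize}

The proof of the main result has three steps. The first shows that thin slabs carry little discontinuity. It adapts the infinite products and commutators of \cite{RS,Mann}. After this step the discontinuity could still be spread over the manifold like Lebesgue measure, which is the new difficulty in the smooth category. The second step shows that it would then be fully visible to periodic diffeomorphisms of arbitrarily small period. The third step superimposes infinitely many such diffeomorphisms and reaches a contradiction. This last construction borrows from the approximation by conjugation method of Anosov and Katok \cite{AK} and from the argument for groups with ample generics \cite{KR}.

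Section \ref{sec:formalism} recalls the two formulations. Section \ref{sec:continuity} proves automatic continuity and can be read on its own. Sections \ref{sec:nets} and \ref{sec:chiralization} treat conformal nets and chiralization, and Section \ref{sec:examples} shows that the hypotheses are needed. Appendix \ref{app:commutators} proves a commutator lemma.

\section{Conformal AQFTs and conformal nets}\label{sec:formalism}

We use light-cone coordinates $x^\pm$ on the Minkowski spacetime $\Mi=\bbR^2$ and on the cylinder $\Cy$, where $(x^+,x^-)\sim(x^++1,x^--1)$. By a \emph{theory} we mean a functor $\AAA$ from the category $\CLoc_2$ of \cite{BGS} to unital $C^\ast$-algebras that satisfies Einstein causality and the time-slice axiom.

\begin{theo}[{\cite[Theorem 4.1]{BGS}}]\label{theo:skeletal}
Restriction to the full subcategory of $\CLoc_2$ on the objects $\Mi$ and $\Cy$ is an equivalence between theories and the functors on this subcategory that satisfy Einstein causality.
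\end{theo}

The morphisms with source $\Mi$ are given by pairs of increasing embeddings of the line. The endomorphisms of $\Cy$ form the group
\[
\Conf=\big(\widetilde{\Diff}\times\widetilde{\Diff}\big)/\bbZ ,
\]
where $\widetilde{\Diff}$ consists of the diffeomorphisms $\gamma$ of $\bbR$ with $\gamma(y+1)=\gamma(y)+1$.\footnote{In \cite{BGS} this group is listed as $\Diff^+(\bbT)^2$. It is a central extension of the latter by $\bbZ$, since $(x^+,x^-)\mapsto(x^++1,x^-)$ is not the identity of the cylinder. Theorem \ref{theo:skeletal} is unaffected.} We write $\Mob\subset\Conf$ for the M\"obius subgroup, and $\Mob_-\subset\Mob$ for the copy of $\widetilde{\mathrm{PSL}}_2(\bbR)$ that acts on $x^-$.

A \emph{double cone} of the cylinder is a set $O=I\times J$, where $I$ and $J$ are open intervals of length less than $1$. Its causal complement $O'$ is again a double cone. We identify $\Mi$ with $(-\frac12,\frac12)^2\subset\Cy$ through $y\mapsto\tan\pi y$, and we write $O\Subset\Mi$ for the bounded double cones of $\Mi$. Periodic extension then embeds $\Diff_c(\bbR)^2$ into $\Conf$.

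Given a theory $\AAA$, put $\alpha_g=\AAA(g)$ for $g\in\Conf$, and let $\AAA_O\subseteq\AAA(\Cy)$ be the image of $\AAA(O)$. By functoriality, $\alpha_g(\AAA_O)=\AAA_{gO}$, and $\alpha_g|_{\AAA_O}$ depends only on $g|_O$. We call $\AAA$ \emph{additive} if the $\AAA_O$ generate $\AAA(\Cy)$ and the images of the $\AAA(O)$ with $O\Subset\Mi$ generate $\AAA(\Mi)$.

\begin{defi}\label{def:admissible}
Let $\pi$ be a representation of $\AAA(\Cy)$ on a separable Hilbert space, and put $\B(O)=\pi(\AAA_O)''$. We call $\pi$ \emph{admissible} if, for all $g\in\Conf$ and all double cones $O$, there is a $\ast$-isomorphism
\[
\beta_g:\B(O)\longrightarrow\B(gO)\qquad\text{with}\qquad\beta_g(\pi(a))=\pi(\alpha_g a)\quad\text{for all }a\in\AAA_O .
\]
\end{defi}

This says that $\pi$ and $\pi\circ\alpha_g$ are locally quasi-equivalent, a standard requirement on state spaces \cite{BFV}. It is a condition on each $g$ separately and says nothing about the dependence on $g$. The maps $\beta_g$ are compatible with inclusions of double cones and satisfy $\beta_g\beta_h=\beta_{gh}$.

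\begin{defi}[{\cite[Section 2]{KL}}]\label{def:net}
A \emph{M\"obius covariant net} is an isotonous and local family of von Neumann algebras $\B(O)$ on a Hilbert space $\HH$, covariant under a continuous positive energy representation $U$ of $\Mob$. It has a unique $U$-invariant unit vector $\Omega$ up to a phase, which is cyclic for the net. It is a \emph{conformal net} if $U$ extends to a continuous projective representation $V$ of $\Conf$ such that $V(g)\B(O)V(g)^\ast=\B(gO)$, and such that $V(g)$ commutes with $\B(O)$ whenever $g|_O=\id$.
\end{defi}

We use the following properties of M\"obius covariant nets, see \cite{BGL} and \cite[Section 2]{KL}.
\begin{itemize}
\item[(N1)] The vector $\Omega$ is cyclic and separating for every $\B(O)$.
\item[(N2)] $\B(O)'=\B(O')$.
\item[(N3)] If double cones $O_i\subseteq O$ cover $O$, then the $\B(O_i)$ generate $\B(O)$.
\item[(N4)] The algebra $\BBB=\bigcup_{O\Subset\Mi}\B(O)$ is irreducible.
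\end{itemize}
The \emph{chiral observables} \cite{Rehren,KL} are $\B_+(I)=\bigcap_J\B(I\times J)$, and similarly $\B_-(J)$. In a conformal net they contain the Virasoro nets generated by $V$.

\section{Automatic continuity}\label{sec:continuity}

Throughout this section $\HH$ is a separable Hilbert space. Its unitary group $\mathrm U(\HH)$, with the strong topology, is a separable metrizable topological group. We write $[g,h]=ghg^{-1}h^{-1}$.

For an open subset $U$ of a smooth manifold, let $G(U)$ be the group of diffeomorphisms that are isotopic to the identity through an isotopy with compact support in $U$. For compact $K$, the diffeomorphisms supported in $K$ form a Polish group $\Diff_K$ in the $C^\infty$-topology. A \emph{null sequence in $U$} is a sequence that converges to the identity in $\Diff_K$ for some compact $K\subset U$. Its terms eventually lie in $G(U)$, and we discard finitely many initial terms without comment.

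\begin{theo}\label{theo:main}
Let $\Sigma$ be a smooth manifold without boundary and let $\pi:G(\Sigma)\to\mathrm U(\HH)$ be any group homomorphism. Then $\pi(g_j)\to1$ for every null sequence $(g_j)$ in $\Sigma$. Hence $\pi$ is continuous on $G(\Sigma)\cap\Diff_K$ for every compact $K$, and on all of $G(\Sigma)$ if $\Sigma$ is compact.
\end{theo}

\begin{cor}\label{cor:aut}
The same holds for homomorphisms to $\Aut(\mathcal R)$ with the $u$-topology, for any von Neumann algebra $\mathcal R$ with separable predual. In particular it holds for projective unitary representations on $\HH$.
\end{cor}
\begin{proof}
The canonical implementation embeds $\Aut(\mathcal R)$ as a topological group into the unitary group of the separable Hilbert space $L^2(\mathcal R)$, see \cite{Haagerup}. For projective representations take $\mathcal R=B(\HH)$.
\end{proof}

Every null sequence in $U_1\cup U_2$ is a product of a null sequence in $U_1$ and a null sequence in $U_2$. In a chart, the first factor is $\id+\chi\,(g_j-\id)$ for a cutoff function $\chi$. By this fragmentation property it suffices to treat $\Sigma=\bbR^d$, and we fix a homomorphism $\pi:G(\bbR^d)\to\mathrm U(\HH)$. A \emph{box} is a product of bounded open intervals. We write $T_t$ for the translation by $t$ in the first coordinate $x_1$, and $A+t$ for $T_t(A)$.

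\paragraph{Continuous vectors:}
For a homomorphism $\rho:G(U)\to\mathrm U(\HH)$ and $\xi\in\HH$, define
\[
\nu_\rho(\xi)=\sup_{(g_j)}\ \limsup_{j\to\infty}\|\rho(g_j)\xi-\xi\| ,
\]
where the supremum is over all null sequences in $U$. We call $\xi$ \emph{continuous} for $\rho$ if $\nu_\rho(\xi)=0$. These vectors form a closed subspace, whose projection we denote by $P_\rho$. The next lemma is a form of the decomposition of de Leeuw and Glicksberg \cite{dLG}.

\begin{lem}\label{lem:projection}
The projection $P_\rho$ lies in the center of $\rho(G(U))''$, and
\[
\|(1-P_\rho)\xi\|\le\nu_\rho(\xi)\le2\,\|(1-P_\rho)\xi\| .
\]
\end{lem}
\begin{proof}
The space of continuous vectors is invariant under the commutant of $\rho$. It is also invariant under $\rho$, because conjugates of null sequences are null. This gives the first claim. The upper bound is clear.

For the lower bound, fix a compact $K\subset U$ and a decreasing base of neighborhoods $\mathcal U_k$ of the identity in $\Diff_K\cap G(U)$, with $\mathcal U_{k+1}^2\subseteq\mathcal U_k$. Let $\eta_k$ be the element of least norm in the closed convex hull $C_k$ of $\rho(\mathcal U_k)\xi$. Every $y\in C_k$ satisfies
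\[
\|y-\eta_k\|^2\le\|y\|^2-\|\eta_k\|^2 .
\]
The norms $\|\eta_k\|$ increase and are bounded, so $\eta_k$ converges to a vector $\eta$. Clearly $\|\eta-\xi\|\le\nu_\rho(\xi)$. For $g\in\mathcal U_{k+1}$ we may take $y=\rho(g)\eta_{k+1}$. It follows that $\rho(g)\eta\to\eta$ as $g\to\id$ in $\Diff_K$.

Thus $\xi$ is within $\nu_\rho(\xi)$ of the subspace of vectors that are continuous for $\Diff_K$. As $K$ exhausts $U$, the projections onto these subspaces decrease to $P_\rho$.
\end{proof}

For $\rho=\pi|_{G(U)}$ we write $P(U)$ and $\nu(U,\xi)$. Then
\begin{equation}\label{eqn:basic}
\nu(U_1\cup U_2,\xi)\le\nu(U_1,\xi)+\nu(U_2,\xi),\qquad\pi(g)P(U)\pi(g)^{-1}=P(gU).
\end{equation}
If $U_n$ increases to $U$, then $P(U_n)$ decreases to $P(U)$. We have to show that $P(Q)=1$ for all boxes $Q$.

\paragraph{Thin sets:}
We need two elementary lemmas.

\begin{lem}\label{lem:times}
Let $(\tau_t)$ be a one-parameter subgroup of $G(\bbR^d)$ and let $\mathcal V$ be a neighborhood of $1$ in $\mathrm U(\HH)$. Then $\pi(\tau_t)\in\mathcal V$ for some arbitrarily small $t>0$.
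\end{lem}
\begin{proof}
The interval $(0,\varepsilon)$ is uncountable and $\mathrm U(\HH)$ is separable. So there are $s\ne s'$ in this interval with $\pi(\tau_s)^{-1}\pi(\tau_{s'})\in\mathcal V\cap\mathcal V^{-1}$. Take $t=|s-s'|$.
\end{proof}

\begin{lem}\label{lem:push}
Let $(g_j)$ be a null sequence supported in $[a,b]\times K$, let $t>0$ and let $c\ge b$. Then
\[
g_j=[F_j,T_t]\,e_j ,
\]
where $(F_j)$ is a null sequence supported in $[a,c+t]\times K$ and $(e_j)$ is a null sequence supported in $[c-t,c+2t]\times K$.
\end{lem}
\begin{proof}
Put $T=T_t$ and
\begin{equation}\label{eqn:roll}
\hat F_j=\lim_{n\to\infty}g_j\,(Tg_jT^{-1})\cdots(T^ng_jT^{-n}).
\end{equation}
On each half-space $\{x_1<R\}$ the product stabilizes after a number of factors that is independent of $j$. So $\hat F_j\to\id$ there, with all derivatives. Moreover $\hat F_jT=g_jT\hat F_j$.

Let $F_j=\id+\chi(x_1)(\hat F_j-\id)$, where $\chi=1$ on $(-\infty,c]$ and $\chi=0$ on $[c+t,\infty)$. This is a null sequence, and $F_jT=g_jTF_j$ on $\{x_1\le c-t\}$. For large $j$ it follows that $[F_j,T]=g_j$ on $\{x_1\le c-t\}$. Both $[F_j,T]$ and $g_j$ are supported in $[a,c+2t]\times K$, so $e_j=[F_j,T]^{-1}g_j$ has the required support.
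\end{proof}

\begin{propo}\label{prop:boxes}
If $Q_1,Q_2,\dots$ are disjoint boxes in a bounded set, then $\nu(Q_n,\xi)\to0$ for every $\xi\in\HH$.
\end{propo}
\begin{proof}
Otherwise, after passing to a subsequence, there is $\delta>0$ such that each $Q_n$ contains a null sequence $(g_{n,j})_j$ with $\|\pi(g_{n,j})\xi-\xi\|>\delta$ for all $j$.

Fix $n$. The sequence is supported in a closed box $[a,b]\times K\subset Q_n$. Take a flow $(\tau_t)$ in $G(Q_n)$ whose generator equals $\partial_1$ near this closed box. By Lemma \ref{lem:times} we can choose $k_n=\tau_t$, with $t>0$ as small as we like, in such a way that $\pi(k_n)\to1$ as $n\to\infty$. For small $t$, the set $[b-t,b+2t]\times K$ lies in a box $S\subset Q_n$ of width $4t$ with $k_n^4(S)\cap S=\emptyset$.

Apply Lemma \ref{lem:push} with $c=b$, and then Proposition \ref{prop:commutators} in $S\cong\bbR^d$. This gives
\[
g_{n,j}=[F_{n,j},k_n]\prod_{i=1}^r[u^i_{n,j},v^i_{n,j}] .
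\]
Here $r$ depends only on $d$, the sequence $(F_{n,j})_j$ is null in $Q_n$, and the sequences $(u^i_{n,j})_j$ and $(v^i_{n,j})_j$ are null in $S$. Since $k_n^4$ moves $S$ off itself, $[u,v]=[[u,k_n^4],v]$ for all $u,v\in G(S)$.

Choose $j=j(n)$ so large that these $2r+1$ diffeomorphisms are within $4^{-n}$ of the identity in the $C^n$-norm. Their products over all $n$ then define elements $F,u^i,v^i\in G(\bbR^d)$. These restrict to the $n$-th factors on $Q_n$, and $k_n$ is supported in $Q_n$. Therefore
\[
g_{n,j(n)}=[F,k_n]\prod_{i=1}^r\big[[u^i,k_n^4],v^i\big] .
\]
The elements $F,u^i,v^i$ do not depend on $n$, and $\pi(k_n)\to1$. Hence $\pi(g_{n,j(n)})\to1$, a contradiction.
\end{proof}

We call a compact set \emph{thin} if it lies in finitely many hyperplanes $\{x_1=c\}$.

\begin{cor}\label{cor:thin}
Let $Z$ be thin, $\xi\in\HH$ and $\varepsilon>0$. Then $Z$ has an open neighborhood $N$ with $\nu(N,\xi)<\varepsilon$. Consequently, $P(U')=P(U)$ whenever $U\subseteq U'$ are open and $U'\setminus U$ lies in a thin set.
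\end{cor}
\begin{proof}
Fix a box $R\subset\bbR^{d-1}$. Put $N_s(c)=(c-s,c+s)\times R$ and $E_c=\lim_{s\downarrow0}\big(1-P(N_s(c))\big)$. By \eqref{eqn:basic} and Lemma \ref{lem:projection}, it suffices to show that $E_c=0$ for all $c$.

The projections $E_c$ are unitarily conjugate to each other. Suppose they are non-zero. For each $c\in[0,1]$, some member $\xi$ of a fixed countable dense subset of $\HH$ satisfies $\|E_c\xi\|>1$. So one $\xi$ works for a strictly monotone sequence $c_n$. Choose $s_n$ such that the boxes $N_{s_n}(c_n)$ are disjoint. Then $\nu(N_{s_n}(c_n),\xi)>1$ for all $n$, contradicting Proposition \ref{prop:boxes}.
\end{proof}

\paragraph{Periodic diffeomorphisms:}
Let $B$ be a box and let $\Lambda\subset\bbR$ be a finite set such that the translates $B+v$, for $v\in\Lambda$, are disjoint. Denote their union by $U$. Repeating a diffeomorphism in every translate gives a homomorphism
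\begin{equation}\label{eqn:diagonal}
\Delta:G(B)\longrightarrow G(U),\qquad\Delta(g)=\prod_{v\in\Lambda}T_v\,g\,T_v^{-1}.
\end{equation}
The next result says that the discontinuities of the different copies cannot cancel.

\begin{propo}\label{prop:diagonal}
$P_{\pi\circ\Delta}=P(U)$.
\end{propo}
\begin{proof}
Clearly $P(U)\le P_{\pi\circ\Delta}$. For the converse we exhaust $B$ by smaller boxes, so we may assume that the translates have disjoint closures. Let $\xi$ be continuous for $\pi\circ\Delta$. By \eqref{eqn:basic} it suffices to show that $\xi$ is continuous for each translate, and we may assume that the translate in question is $B=(a,b)\times B'$ itself. Write $\Delta(g)=g\,\Delta'(g)$, where $\Delta'$ is the product of the other copies.

For $a<s\le b$ put $B^s=(a,s)\times B'$ and $p_s=P(B^s)$. Let $q_s$ be the projection onto the vectors that are continuous for the restriction of $\pi\circ\Delta'$ to $G(B^s)$. Both families are decreasing and left continuous in $s$. They commute with each other, because they lie in the commuting algebras $\pi(G(B))''$ and $\pi(\Delta'G(B))''$.

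By Lemma \ref{lem:projection}, $p_s$ and $q_s$ commute with $\pi(\Delta G(B^s))$. So $p_s\xi$ and $q_s\xi$ are continuous for $\pi\circ\Delta$ on $G(B^s)$. A vector that is continuous for two of the homomorphisms $\pi$, $\pi\circ\Delta'$ and $\pi\circ\Delta$ is continuous for the third. Hence
\[
p_s\xi=q_sp_s\xi=q_s\xi .
\]
Define commuting self-adjoint operators with spectrum in $[a,b]$ by
\[
X=a+\int_a^bp_s\,\mathrm ds,\qquad Y=a+\int_a^bq_s\,\mathrm ds .
\]
Then $p_s=1_{\{X\ge s\}}$ and $X\xi=Y\xi$. Corollary \ref{cor:thin} gives $p_s\to1$ as $s\downarrow a$, so $1_{\{X=a\}}=0$. Also $1_{\{X=b\}}=P(B)$. It therefore remains to show that the joint spectral projection
\[
E=1_{\{X=Y,\ a<X<b\}}
\]
vanishes.

Let $(\gamma_\lambda)$ be the flow of a vector field on $\bbR$ that is positive on $(a,b)$ and zero elsewhere. Extend $\gamma_\lambda\times\id$ from $\overline B$ to a flow $(\tilde\gamma_\lambda)$ in $G(\bbR^d)$ that is trivial on the other translates. Conjugation by $\pi(\tilde\gamma_\lambda)$ fixes $Y$ and sends $p_s$ to $p_{\gamma_\lambda(s)}$. So it sends $X$ to $\gamma_{-\lambda}(X)$, and it sends $E$ to
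\[
1_{\{\gamma_{-\lambda}(X)=Y,\ a<X<b\}} .
\]
The flow acts freely on $(a,b)$, so these uncountably many projections are mutually orthogonal. Since $\HH$ is separable, $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that $P(Q)\ne1$ for some box $Q$. After a conjugation we may assume $Q=(0,1)\times Q'$. Pick a unit vector $\xi$ with $P(Q)\xi=0$. Let $(\tau_t)$ be the flow of a compactly supported vector field that equals $\partial_1$ on $[-1,2]\times\overline{Q'}$.

We construct numbers $1=t_0>t_1>\cdots>0$, finite sets $\Lambda_n\subset[0,1)$ with $\Lambda_0=\{0\}$, and elements $h_1,h_2,\ldots\in G(Q)$. The translates of $B_n=(0,t_n)\times Q'$ by $\Lambda_n$ will be disjoint subsets of $Q$. Let $U_n$ be their union and let $\Delta_n$ be the corresponding homomorphism \eqref{eqn:diagonal}. The vectors $\xi_n=\pi(h_1\cdots h_n)^{-1}\xi$ will satisfy
\begin{equation}\label{eqn:induction}
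\|(1-P(U_n))\xi_n\|>\tfrac12 .
\end{equation}
This holds for $n=0$. Let $n\ge1$ and put $\eta=\xi_{n-1}$.

\medskip\noindent\emph{Choice of the period.}
By \eqref{eqn:induction}, Proposition \ref{prop:diagonal} and Lemma \ref{lem:projection}, there is a null sequence $(g_j)$ in $B_{n-1}$ with
\begin{equation}\label{eqn:bad}
\|\pi(\Delta_{n-1}g_j)\eta-\eta\|>\tfrac12\qquad\text{for all }j .
\end{equation}
It is supported in some $[a,b]\times K\subset B_{n-1}$. The end faces of the translates of $B_{n-1}$ form the thin set
\[
Z=\bigcup_{v\in\Lambda_{n-1}}\{v,\,v+t_{n-1}\}\times\overline{Q'} .
\]
Take an open $N\supset Z$ with $\nu(N,\eta)<\frac18$. Choose $t=t_n>0$ such that the following hold, where $m=\lfloor t_{n-1}/t\rfloor$.
\begin{itemize}
\item[(i)] $b\le(m-3)t$, and the closed $6t$-neighborhood $C$ of $Z$ lies in $N$.
\item[(ii)] The set $D=\bigcup_{v\in\Lambda_{n-1}}(v,v+mt)\times Q'$ satisfies $\|(1-P(D))\eta\|>\frac12$.
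\item[(iii)] $\|\pi(\tau_t)\eta-\eta\|<\frac18$, and $\pi(\tau_t)$ is within $1/n$ of $1$ in a fixed metric on $\mathrm U(\HH)$.
\end{itemize}
Conditions (i) and (ii) hold for all small $t$, and Lemma \ref{lem:times} provides (iii). Put
\[
\Lambda_n=\Lambda_{n-1}+\{0,t,\dots,(m-1)t\}.
\]
Then $U_n\subseteq D$, and $P(U_n)=P(D)$ by Corollary \ref{cor:thin}.

\medskip\noindent\emph{Choice of $h_n$.}
Since $\nu(N,\eta)<\frac18$, there is a neighborhood $\mathcal U$ of the identity in $\Diff_C$ such that
\[
\|\pi(w)\eta-\eta\|<\tfrac18\qquad\text{for all }w\in\mathcal U .
\]
Lemma \ref{lem:push} with $c=(m-3)t$ gives $g_j=[F_j,T_t]e_j$. All of $F_j$, $T_tF_jT_t^{-1}$ and $e_j$ are supported in $B_{n-1}$. Moreover $\Delta_{n-1}F_j\in G(D)$ and $\Delta_{n-1}e_j\in\Diff_C$.

Fix a large $j$ and put $g=\Delta_{n-1}g_j$, $h_n=\Delta_{n-1}F_j$ and $e=\Delta_{n-1}e_j$. We take $j$ so large that $e\in\mathcal U$, that $h_n$ moves every point by less than $t$, and that $h_n$ meets the smallness condition stated below. Then
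\begin{equation}\label{eqn:g}
g=[h_n,\tau_t]\,e .
\end{equation}
As $\pi(h_n)$ commutes with $P(D)=P(U_n)$, condition (ii) gives \eqref{eqn:induction} for $n$.

\medskip\noindent\emph{Control of the later terms.}
Let $L_n$ be the closure of $\Delta_n(G(B_n))$ in $\Diff_{\overline Q}$. It contains $h_k$ for all $k>n$.

For $f\in\Delta_n(G(B_n))$, the maps $f$ and $\tau_tf\tau_t^{-1}$ consist of copies of one diffeomorphism, indexed by $\Lambda_n$ and by $\Lambda_n+t$ respectively. These copies cancel in $[f,\tau_t]$, except on the boxes $B_n+v$ and $B_n+v+mt$ with $v\in\Lambda_{n-1}$. So $[f,\tau_t]$ is supported within distance $t$ of $Z$, and the same holds for all $f\in L_n$. By continuity there is a neighborhood $\mathcal W_n$ of the identity in $L_n$ such that
\begin{equation}\label{eqn:tail}
h_n[f,\tau_t]h_n^{-1}\in\mathcal U\qquad\text{for all }f\in\mathcal W_n .
\end{equation}
Let $\mathcal W_0$ be a neighborhood of the identity in $\Diff_{\overline Q}$ that lies in $G(\bbR^d)$.

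The smallness condition is chosen so that each product $f_k=h_{k+1}h_{k+2}\cdots$ converges and lies in $\mathcal W_k$. To be specific, fix a complete metric on $\Diff_{\overline Q}$ and radii $\varepsilon_k>0$ such that $\mathcal W_k$ contains the closed $\varepsilon_k$-ball of $L_k$ around the identity. We require that $h_{k+1}\cdots h_n$ be within $2^{-n}\varepsilon_k$ of $h_{k+1}\cdots h_{n-1}$ for all $k<n$. These are finitely many open conditions on $h_n$, and the identity satisfies them. This completes the construction.

\medskip\noindent\emph{The contradiction.}
Put $h=f_0\in G(\bbR^d)$. Fix $n$, keep the notation of stage $n$, and write $h=p\,h_nf_n$ with $p=h_1\cdots h_{n-1}$. By \eqref{eqn:tail}, the element $w=h_n[f_n,\tau_t]h_n^{-1}$ lies in $\mathcal U$. Using \eqref{eqn:g} we find
\[
p^{-1}h\,\tau_t\,h^{-1}p=w\,[h_n,\tau_t]\,\tau_t=w\,g\,e^{-1}\tau_t ,
\]
and hence
\[
g=w^{-1}\,\big(p^{-1}h\tau_th^{-1}p\big)\,\tau_t^{-1}\,e .
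\]
The function $k\mapsto\|\pi(k)\eta-\eta\|$ is subadditive and invariant under inversion, and $\pi(p)\eta=\xi$. So \eqref{eqn:bad} and (iii) yield
\[
\tfrac12<\tfrac38+\big\|\pi(h)\,\pi(\tau_{t_n})\,\pi(h)^{-1}\xi-\xi\big\| .
\]
But $h$ is fixed and $\pi(\tau_{t_n})\to1$, so the last term tends to $0$. This contradiction proves the theorem.
\end{proof}

\section{From conformal AQFTs to conformal nets}\label{sec:nets}

We now return to the theories of Section \ref{sec:formalism}. The first consequence of automatic continuity needs no assumption on the energy and no invariant state.

\begin{theo}\label{theo:continuous}
In every admissible representation of a theory, the map $g\mapsto\beta_g(x)$ is strongly continuous on $\Conf$, for each double cone $O$ and each $x\in\B(O)$.
\end{theo}
\begin{proof}
By the group law it suffices to consider a sequence $g_j\to\id$. Choose a double cone $\tilde O=\tilde I\times\tilde J$ that contains $\overline O$. On $O$, the sequence $g_j$ agrees with a pair $(\gamma_j^+,\gamma_j^-)$ of null sequences in $\tilde I$ and $\tilde J$. The groups $G(\tilde I)$ and $G(\tilde J)$, extended periodically, preserve $\tilde O$. They therefore act by automorphisms on $\B(\tilde O)$, which has separable predual. By Corollary \ref{cor:aut}, $\beta_{(\gamma_j^+,\gamma_j^-)}\to\id$ in the $u$-topology. This implies $\beta_{g_j}(x)\to x$ strongly.
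\end{proof}

\begin{rem}
The same argument shows that the continuity axiom for the coordinate-free nets of \cite{BDH}, with separable preduals, follows from functoriality. If embeddings $f_j$ of a compact interval converge to $f$, then $f_j=g_jf$ for a null sequence $(g_j)$ in a slightly larger target interval.
\end{rem}

Let $\AAA$ be additive, and let $\omega$ be a $\Mob$-invariant state on $\AAA(\Cy)$ whose GNS representation $(\pi,\HH,\Omega)$ is admissible. The formula $U(g)\pi(a)\Omega=\pi(\alpha_ga)\Omega$ defines a unitary representation of $\Mob$, which is continuous by Theorem \ref{theo:continuous}. The following definition therefore makes sense.

\begin{defi}
Such a state $\omega$ is a \emph{vacuum} if $U$ has positive energy and its only invariant vectors are the multiples of $\Omega$.
\end{defi}

For a vacuum, $(\B,U,\Omega)$ is a M\"obius covariant net.

\begin{lem}\label{lem:chiral}
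Let $\B$ be a M\"obius covariant net. If $y\in\B(I\times J)$ commutes with the $x^-$-translations of $\Mi$, then $y$ commutes with $U(\Mob_-)$ and lies in $\B_+(I)$.
\end{lem}
\begin{proof}
The vector $y\Omega$ is fixed by a unipotent one-parameter subgroup of $\Mob_-$. By the Mautner phenomenon \cite{Moore} it is fixed by all of $\Mob_-$. For $m\in\Mob_-$ near the identity, $y$ and $U(m)yU(m)^\ast$ lie in a common local algebra and agree on $\Omega$. They are equal by (N1). The claims follow because $\Mob_-$ is connected and acts transitively on the intervals $J$.
\end{proof}

\begin{theo}\label{theo:net}
\begin{itemize}
\item[a)] Let $\omega$ be a vacuum of an additive theory. There is a unique projective unitary representation $V$ of $\Conf$ with $\Ad V(g)=\beta_g$ on all $\B(O)$. It is continuous and extends $U$. Hence $\B$ is a conformal net.
\item[b)] Every conformal net $\B$ on a separable Hilbert space arises in this way from an additive theory $\AAA_\B$, where $\AAA_\B(\Mi)$ is the norm closure of $\BBB$.
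\item[c)] In the situation of a), the GNS representation defines a morphism of theories $\AAA\to\AAA_\B$ whose image is weakly dense in every $\B(O)$.
\end{itemize}
\end{theo}
\begin{proof}
Item a): For $\gamma\in\Diff_c(\bbR)$ we write $\beta_\gamma$ for $\beta_{(\gamma,\id)}$. It is an automorphism of $\BBB$. If $O=I\times J\Subset\Mi$ and $\supp\gamma\subset I$, then $\beta_\gamma$ preserves $\B(O)$ and is trivial on $\B(O')$. We first show that $\beta_\gamma$ is inner, using the commutation of spacelike localized morphisms from \cite{DHR}.

Let $O_1\Subset\Mi$. By (N1), the isomorphism $\beta_\gamma:\B(O_1')\to\B(\gamma O_1')$ is implemented by a unitary $u$. If a double cone $\tilde O\Subset\Mi$ contains $O\cup O_1$, then $u$ commutes with $\B(\tilde O')$. So $u\in\B(\tilde O)$ by (N2). Thus $\beta_\gamma=\Ad u\circ\rho$, where the automorphism $\rho$ of $\BBB$ preserves all such $\B(\tilde O)$ and is trivial on the double cones spacelike to $O_1$.

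Take $O_1$ in the right spacelike complement of $O$, and let $\delta\in\Diff_c(\bbR)$ also be supported in $I$. We claim that $\rho$ commutes with $\beta_\delta$. Given $\tilde O\supseteq O\cup O_1$, choose $O_2$ in the left spacelike complement of $\tilde O$. Let $w$ be a unitary that implements $\beta_\delta$ on $\B(O_2')\supseteq\B(\tilde O)$. As before, $w$ belongs to the algebra of the smallest double cone containing $O\cup O_2$. That double cone is spacelike to $O_1$, so $\rho(w)=w$. For $x\in\B(\tilde O)$ we get
\[
\rho(\beta_\delta x)=\rho(wxw^\ast)=w\rho(x)w^\ast=\beta_\delta(\rho x),
\]
which proves the claim. Consequently $\beta_{[\gamma,\delta]}=\Ad\big(u\,\beta_\delta(u)^\ast\big)$ on $\BBB$. The group $\Diff_c(\bbR)$ is perfect, by Proposition \ref{prop:commutators}. So for every $\gamma$ there is a unitary $v\in\BBB$ with $\beta_\gamma=\Ad v$ on $\BBB$.

Next we extend this equality to the cylinder. By (N4), $v$ is unique up to a phase. The affine group of the $x^-$-line preserves $\Mi$ and commutes with $(\gamma,\id)$, so it multiplies $v$ by a character. Translations are commutators in the affine group and hence fix $v$. By Lemma \ref{lem:chiral}, $v$ commutes with $U(\Mob_-)$.

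Choose $O_0=I_0\times J_0\Subset\Mi$ with $v\in\B(O_0)$ and $\supp\gamma\subset I_0$. The maps $\beta_\gamma$ and $\Ad v$ agree on $\BBB$, and both are trivial on $\B(O_0')$. Both commute with the action of $\Mob_-$, and the images of $\Mi\cup O_0'$ under $\Mob_-$ cover the cylinder. So they agree on a double cone around every point. By (N3) and normality they agree on every $\B(O)$.

The same holds for the other chirality. The group $\Conf$ is generated by $\Mob$ and $\Diff_c(\bbR)^2$, so every $\beta_g$ is implemented by a unitary $V(g)$. By (N4) it is unique up to a phase. Hence $V$ is a projective representation extending $U$. By fragmentation, a sequence tending to the identity in $\Conf$ is a product of four null sequences, each supported in one arc of one chirality. Corollary \ref{cor:aut} now shows that $V$ is continuous. The remaining conditions in Definition \ref{def:net} are properties of the $\beta_g$.

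\medskip
Item b): Let $\AAA_\B(\Mi)$ be the norm closure of $\BBB$. Let $\AAA_\B(\Cy)$ be the $C^\ast$-algebra generated by all $\B(O)$, with $\Conf$ acting by $\Ad V$. A morphism $f:\Mi\to\Mi$ or $f:\Mi\to\Cy$ agrees on each $O\Subset\Mi$ with some $g\in\Conf$. Put
\[
\AAA_\B(f)(x)=V(g)\,x\,V(g)^\ast\qquad\text{for }x\in\B(O).
\]
Two choices of $g$ differ by an element that is trivial on $O$, so this is well defined. These maps are compatible and isometric, and they extend to the norm closure. They are functorial, and they satisfy Einstein causality because $\B$ is local. Theorem \ref{theo:skeletal} extends them to a theory, which is additive by construction.

The algebra $(\AAA_\B)_O$ is the norm closure of the union of the $\B(O_1)$ with $\overline{O_1}\subset O$. By (N3) it is weakly dense in $\B(O)$. So $\Omega$ defines a vacuum, and its net is $\B$.

\medskip
Item c): The components are $\pi$ and $\pi\circ\AAA(\iota)$, where $\iota:\Mi\to\Cy$ is the inclusion. They take values in $\AAA_\B$ by additivity. Naturality can be checked on double cones, where it is the identity $\pi\circ\alpha_g=\Ad V(g)\circ\pi$. Weak density holds by the definition of $\B(O)$.
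\end{proof}

\begin{rem}
The generators of $V$ are the two chiral components of the stress-energy tensor, see \cite[Section 2]{KL} and \cite{Carpi}. So a theory with a vacuum has central charges $c_\pm$, and the classification results for conformal nets apply to it. Admissibility is also necessary for item a), since any unitary implementation of $\alpha_g$ provides the isomorphisms $\beta_g$.
\end{rem}

\section{Chiralization}\label{sec:chiralization}

The chiralization functor of \cite[Section 5]{BGS} assigns to the line the algebra $\AAA(\Mi)^{\mathrm{inv}_-}$. It consists of the elements fixed by $\AAA(\id,k)$ for all increasing embeddings $k:\bbR\to\bbR$. It was proposed there as a categorical version of Rehren's chiral observables. We can now compare the two constructions.

\begin{theo}\label{theo:chiral}
For a conformal net $\B$, the algebra $\AAA_\B(\Mi)^{\mathrm{inv}_-}$ is the norm closure of $\bigcup_I\B_+(I)$, where $I$ runs over the bounded intervals of the light ray. It contains $V(\gamma,\id)$ for all $\gamma\in\Diff_c(\bbR)$. The same holds with the chiralities exchanged.
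\end{theo}
\begin{proof}
Let $y\in\B_+(I)$ and let $k$ be an embedding. On a given bounded interval $J$, the map $k$ agrees with some $\tilde k\in\Diff_c(\bbR)$. The latter is the identity on some other bounded interval $J_1$. Since $y$ lies in both $\B(I\times J)$ and $\B(I\times J_1)$, we have $\AAA_\B(\id,k)y=\Ad V(\id,\tilde k)y=y$.

Conversely, let $x$ be invariant and let $\varepsilon>0$. Choose $x_0\in\B(I\times J)$, with $I\times J\Subset\Mi$, such that $\|x-x_0\|\le\varepsilon$. The translates of $x_0$ in the positive $x^-$-direction lie in the algebra of $I\times(\inf J,\infty)$, which is a double cone of the cylinder. They all have distance at most $\varepsilon$ from $x$. Let $y$ be a weak cluster point of their averages over $[0,S]$ as $S\to\infty$. Then $y$ is translation invariant and $\|x-y\|\le\varepsilon$. By Lemma \ref{lem:chiral}, $y\in\B_+(I)$.

Finally, if $\supp\gamma\subset I$, then $V(\gamma,\id)$ commutes with $\B((I\times J)')$ for every $J$. So it lies in $\B_+(I)$ by (N2).
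\end{proof}

In particular, this chiral component reduces to the scalars only if the diffeomorphisms of $x^+$ act trivially.

\section{Examples}\label{sec:examples}

We close by showing that separability and local quasi-equivalence cannot be dropped, and by explaining the choice of $C^\ast$-algebras as the target category.

\begin{ex}
Let $\AAA(\Mi)$ and $\AAA(\Cy)$ be the tensor products of copies of the $2\times2$ matrices indexed by the points of $\bbR$ and of $\bbT$ respectively. A morphism acts on the tensor factors through its $x^+$-component. This defines an additive theory. The product of copies of one pure state is invariant under $\Conf$, so all $\alpha_g$ are unitarily implemented in its GNS representation. Spin flips at different points create orthogonal vectors, so the translations act discontinuously. The Hilbert space is not separable.
\end{ex}

\begin{ex}
Take the tensor product of countably many copies of $\AAA_\B$, where $\B$ is a non-trivial chiral conformal net. The product of the vacua is M\"obius invariant and has positive energy, and its Hilbert space is separable. Carpi and Weiner \cite{CW} showed that the resulting net is not diffeomorphism covariant. By Theorem \ref{theo:net}, this state cannot be admissible.
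\end{ex}

The framework of \cite{BGS} also allows theories with values in von Neumann algebras. There, diffeomorphisms with arbitrary behavior at infinity must act normally on $\AAA(\Mi)$. This turns out to be very restrictive.

\begin{propo}
Let $\AAA$ take values in von Neumann algebras, and suppose that $\AAA(\Mi)$ has separable predual. Then every normal translation invariant state on $\AAA(\Mi)$ is invariant under $\Diff_c(\bbR)^2$.
\end{propo}
\begin{proof}
Let $\pi$ be the canonical implementation of the group of all increasing diffeomorphisms of one light ray. Let $\xi$ be the vector of the state in the natural cone. It is fixed by the translations.

Let $u_0,v_0$ be supported in a compact interval $S$, contained in a bounded open interval $I$. Choose disjoint translates $I_n$ of $I$ that tend to infinity, and let $S_n,u_n,v_n$ be the corresponding translates of $S,u_0,v_0$. By Lemma \ref{lem:times} there are $k_n\in G(I_n)$, different from the identity, with $\pi(k_n)\to1$. Choose $c_n\in G(I_n)$ such that $c_nk_nc_n^{-1}$ moves $S_n$ off itself.

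The products $u=\prod u_n$, $v=\prod v_n$ and $c=\prod c_n$ are diffeomorphisms of $\bbR$, and
\[
[u_n,v_n]=\big[[u,ck_nc^{-1}],v\big].
\]
So $\pi([u_n,v_n])\to1$. By translation invariance, $\|\pi([u_n,v_n])\xi-\xi\|$ does not depend on $n$. Hence $\pi([u_0,v_0])$ fixes $\xi$. As $\Diff_c(\bbR)$ is perfect, the claim follows.
\end{proof}

The vacuum of a conformal net with a non-zero stress-energy tensor is not invariant in this sense. Indeed, invariance and (N4) would make $V(g)\Omega$ a multiple of $\Omega$ for all $g\in\Diff_c(\bbR)^2$, and then $V(g)$ would be a scalar by (N1). So such a net cannot come from a theory of this kind with a normal vacuum. The von Neumann completion has to be taken locally, as in Theorem \ref{theo:net}.

\appendix

\section{Null sequences are products of commutators}\label{app:commutators}

For $d\ge2$, statements of the following kind are proven in \cite{HRT,Militon}. We claim no novelty for it, but we include a proof that also covers $d=1$. It combines Mather's rolling-up construction \cite{Mather} with Herman's theorem \cite{Herman}. The latter states that, for a Diophantine translation $R_\alpha$ of $\bbT^d$, every smooth diffeomorphism $f$ near $R_\alpha$ can be written as
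\[
f=R_\lambda\,h\,R_\alpha\,h^{-1},
\]
where $(\lambda,h)\to(0,\id)$ as $f\to R_\alpha$.

\begin{propo}\label{prop:commutators}
There is $r=r(d)$ such that every null sequence in $\bbR^d$ is a product of $r$ commutators of null sequences in $\bbR^d$. In particular, $G(\bbR^d)$ is perfect.
\end{propo}
\begin{proof}
The last claim follows from the first, because an isotopy can be cut into small steps. We prove the first claim for $\Sigma_k=\bbT^k\times\bbR^{d-k}$, with a number $r_k$, by descending induction on $k$.

We may allow some entries of the commutators to be constant in $j$, provided that they can be chosen arbitrarily close to the identity and all supports stay in one compact set. Indeed, we can then let these entries tend to the identity sufficiently slowly as $j\to\infty$.

Let $k=d$. Herman's theorem, applied to $g_jR_\alpha$, gives $g_j=R_{\lambda_j}[h_j,R_\alpha]$ with $\lambda_j\to0$ and $h_j\to\id$. Here $\alpha$ can be chosen arbitrarily small. The translations lie in $\mathrm{PSL}_2(\bbR)^d$. For non-commuting $b_1,b_2\in\mathrm{PSL}_2(\bbR)$ near $1$, the map $(a_1,a_2)\mapsto[a_1,b_1][a_2,b_2]$ is a submersion at $(1,1)$, because the images of $1-\Ad b_1$ and $1-\Ad b_2$ are distinct planes. So $R_{\lambda_j}$ is a product of two commutators of the allowed kind, and we can take $r_d=3$.

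Now let $k<d$ and write $\Sigma_k=\bbR\times\Sigma'$. Let $g=(g_j)$ be a null sequence supported in $[a,b]\times K$. Choose a relatively compact open $\Sigma''\subseteq\Sigma'$ that contains $K$ and is diffeomorphic to $\Sigma'$. Fix $0<t\le1$ and put $T=T_t$.

Let $\mathcal G$ be the group of those sequences of diffeomorphisms of $\bbR\times\Sigma''$, modulo initial terms, that have the following properties for some $R$ and some compact $K''\subseteq\Sigma''$:
\begin{itemize}
\item all terms are trivial outside $[-R,\infty)\times K''$;
\item all terms commute with $T$ on $\{x_1\ge R\}$;
\item the terms converge to the identity with all derivatives.
\end{itemize}
The null sequences form a normal subgroup $\mathcal N\subset\mathcal G$. The periodic behavior for large $x_1$ identifies $\mathcal G/\mathcal N$ with the group of null sequences in $(\bbR/t\bbZ)\times\Sigma''\cong\Sigma_{k+1}$. For surjectivity, lift such a sequence periodically and cut it off in $b\le x_1\le b+1$. The automorphism $F\mapsto F'=TFT^{-1}$ of $\mathcal G$ acts trivially on $\mathcal G/\mathcal N$.

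Formula \eqref{eqn:roll} defines $F=(\hat F_j)$ with $g=FF'^{-1}$. For large $j$, the relation $\hat F_jT=g_jT\hat F_j$ shows that $\hat F_j-\id$ is $t$-periodic on $\{x_1\ge b\}$. So $F\in\mathcal G$. By the induction hypothesis,
\[
F=C\prod_{i=1}^{r_{k+1}}[A_i,B_i],\qquad C\in\mathcal N,\quad A_i,B_i\in\mathcal G ,
\]
where $A_i$ and $B_i$ are lifts cut off as above.

Call a commutator \emph{mixed} if one entry is in $\mathcal N$ and the other is in $\mathcal G$. Conjugates and inverses of mixed commutators are mixed. The identity
\[
[nA,B]=\big[n,[A,B]\big]\,[A,B]\,[n,B]
\]
shows that multiplying one entry of $[A,B]$ by $n\in\mathcal N$ changes it by two mixed commutators. Since $A_i'\in\mathcal NA_i$ and $B_i'\in\mathcal NB_i$, it follows that $g=FF'^{-1}$ is a product of $4r_{k+1}$ mixed commutators and of $CC'^{-1}=[C,T]$.

Whatever the value of $t$, all elements of $\mathcal N$ that occur here are eventually supported in $[a-1,b+3]\times\Sigma''$. So we can cut off the other entry of each mixed commutator in $b+3\le x_1\le b+4$ without changing the commutator. This turns it into a commutator of null sequences.

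Finally, $[C,T]=[C,\tau_t]$, where $(\tau_t)$ is the flow of a fixed compactly supported vector field that equals $\partial_1$ on $[a-1,b+4]\times\overline{\Sigma''}$. Since $\tau_t\to\id$ as $t\to0$, this commutator is of the allowed kind. Hence we can take $r_k=4r_{k+1}+1$.
\end{proof}

\end{document}
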